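# Aligning a random graph with an arbitrary graph in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G\sim\mathcal G(n,q)$ have average degree $n^{\Omega(1)}$. We give a polynomial-time algorithm that, for almost every $G$ and *every* graph $H$, finds a vertex correspondence whose edit distance is within a factor $1+\varepsilon$ of optimal. We also approximate the quadratic assignment statistic for network correlation. As a consequence, correlated random graphs of such degree can be tested and matched at any constant correlation after an adversary alters a constant fraction of the edges of both graphs. For $q=o(1)$, matching remains possible when the edge probabilities are unknown and inhomogeneous. The algorithm relaxes permutations to orthogonal matrices and uses the noncommutative Grothendieck inequality. The main estimate shows that a constant number of guessed vertices makes this relaxation rigid.

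## 1. Introduction

We identify a graph on $[n]$ with its edge set. For a permutation $\pi$, put
$$\mathrm{ov}_\pi(G,H)=|\{ij\in G:\pi(i)\pi(j)\in H\}|,\qquad \mathrm{dist}_\pi(G,H)=|G|+|H|-2\,\mathrm{ov}_\pi(G,H).$$
The graph edit distance is $\min_\pi\mathrm{dist}_\pi$. The quadratic assignment statistic $\max_\pi\mathrm{ov}_\pi$ is the natural test for correlation between two networks. Because it appears intractable, Mao, Wu, Xu and Yu [MWXY1] replaced it by signed tree counts. We show that at polynomial degrees the statistic itself can be approximated, with no noise model at all.

### Previous results

**Independent noise.** For correlated Erdős–Rényi graphs with correlation $\rho$, tree counting gives detection [MWXY1] and recovery [MWXY2] when $\rho^2$ exceeds Otter's constant $0.338\ldots$. Following Barak et al. [BCLSS], Ding and Li [DL] obtained polynomial-time recovery for every constant $\rho$ at degree $n^{\Omega(1)}$. An analogue for dense geometric graphs is in [HJLL]. For general inhomogeneous graphs, [DFW] requires correlation $1-O(\log^{-2}n)$. For two-community block models, [CR] works above Otter's threshold. These last two results also cover much sparser graphs than ours.

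**Adversarial noise.** Ameen and Hajek [AH] proved robustness guarantees for the inefficient maximum-overlap estimator. The best efficient guarantee I know is due to Li [Li]. It concerns Gaussian matrices whose corruptions are confined to a principal submatrix of side $o(n/\log^{20}n)$.

**Arbitrary second graph.** Babai, Erdős and Selkow [BES] test *exact* isomorphism between almost every $G$ and every $H$. Arora, Frieze and Kaplan [AFK] approximate edit distance within $\varepsilon n^2$ in time $n^{O(\varepsilon^{-2}\log n)}$. Dahan, Grohe, Neuen and Novotný [DGNN] make this polynomial for bounded VC dimension, which excludes $\mathcal G(n,1/2)$. In the worst case, robust graph isomorphism is hard under Feige's hypothesis [OWWZ].

### New results

Throughout, $\varepsilon,\gamma\in(0,1)$ are fixed, $d=nq$, and
$$n^\gamma\le d\le n/2 .$$
"Whp" means with probability $1-o(1)$. Algorithms are randomized and are given $q$.

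**Theorem 1 (edit distance).** There is a polynomial-time algorithm such that whp $G\sim\mathcal G(n,q)$ has the following property. For every graph $H$ on $[n]$, on input $(G,H)$ the algorithm returns, with probability at least $1-e^{-n}$, a permutation $\pi$ with
$$\mathrm{dist}_\pi(G,H)\le(1+\varepsilon)\min_\sigma\mathrm{dist}_\sigma(G,H).$$

The graph $H$ may depend on $G$ in any way. In the next theorem the random graph is not even observed.

**Theorem 2 (quadratic assignment).** There are $\eta,\xi>0$, depending only on $\varepsilon,\gamma$, and a polynomial-time algorithm such that whp $G\sim\mathcal G(n,q)$ has the following property. Let $H$ be any graph with $|H|\le nd/\varepsilon$, and let $F$ be any graph with
$$|F\setminus G|\le\xi nd\quad\text{if } q<\eta,\qquad\qquad |F\triangle G|\le\xi nd\quad\text{if } q\ge\eta .$$
On input $(F,H)$ the algorithm returns, with probability at least $1-e^{-n}$, a permutation $\pi$ with
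$$\mathrm{ov}_\pi(F,H)\ge\max_\sigma\mathrm{ov}_\sigma(F,H)-\varepsilon nd.$$

In particular, for $q<\eta$ the theorem covers every subgraph of $G$.

For the statistical application, fix $\beta\in(0,1]$ and a hidden permutation $\pi^*$. Let $G,H_0$ be random graphs for which the pairs $(\mathbf 1_{e\in G},\mathbf 1_{\pi^*(e)\in H_0})$ are independent over $e$. We consider two models.

- **(ER)** Both marginals are Bernoulli$(q)$, with correlation $\rho\ge\beta$.
- **(Inh)** $q=o(1)$, all edge probabilities are at most $q$, and every vertex has at least $\beta d$ common edges in expectation. The laws of the pairs are otherwise arbitrary and unknown.

**Theorem 3 (robust matching).** There is $\xi=\xi(\varepsilon,\gamma,\beta)>0$ such that the following holds in either model. An adversary sees everything and edits up to $\xi nd$ pairs in each graph. From the edited graphs, a polynomial-time algorithm whp recovers $\pi^*$ on all but $\varepsilon n$ vertices. If at most $\xi d$ pairs are edited at each vertex, it whp recovers $\pi^*$ exactly. Moreover, (ER) can be distinguished whp, in polynomial time, from two independent $\mathcal G(n,q)$ graphs, with the adversary acting under both hypotheses.

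Taking signs of entries turns correlated Gaussian Wigner matrices into (ER) with $q=1/2$. So a $1-\varepsilon$ fraction of their matching can be recovered after $\Omega(n^2)$ arbitrarily placed corruptions.

The exponent of the running time depends on the fixed parameters and is large. The theorems say nothing about $d=n^{o(1)}$ or $\varepsilon=o(1)$. The low-degree lower bounds of [DDL] suggest that both restrictions are necessary, even for independent noise.

### Method and credit

Relaxing permutations to orthogonal matrices usually discards everything except the spectra. We guess the partners of a constant number of *seed* vertices and use them to split each adjacency matrix into a tuple of matrices. On the random side, this tuple is nearly orthogonal to all its rotations except those with substantial diagonal. Hence an arbitrary second tuple can correlate with only a bounded number of essentially different rotations. We find these with the algorithm of Naor, Regev and Vidick [NRV]. Their large entries give short lists of candidate partners. A second use of the same idea optimizes over the lists.

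Guessing seeds appears in [DL], multiplying by seed adjacencies in [HJLL], and large seed neighbourhoods in [MX]. The rigidity property is a form of quantum expansion, and its trace proof follows an idea from [HT, P]. The greedy decomposition follows [FK, NRV]; its use for list decoding is inspired by [JST]. The rounding of matchings follows [AFK].

### Conventions

We write $\|\cdot\|$ for the operator norm of a matrix and the Euclidean norm of a vector or tuple. A *contraction* is a matrix of norm at most 1. The matrix $I_T$ is the coordinate projection onto $T$, and $\circ$ is the entrywise product. Constants $C,c$ are absolute in Section 2 and may later depend on $\varepsilon,\gamma$. Real computations are done to inverse-polynomial precision.

Let $A$ be the adjacency matrix of $G\sim\mathcal G(n,q)$, and let $\bar A=A-\mathbb EA$. By Chernoff's bound and [LR, Theorem 5.2], whp:

- **(G1)** All degrees are $(1+o(1))d$, and all codegrees are at most $(q+o(1))d$.
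- **(G2)** $\|\bar A\|\le C\sqrt d$.

These imply, for each fixed integer $p$ with $d^p\ge n$,
$$\operatorname{tr}A^{2p}\le(2d)^{2p}+n(C\sqrt d)^{2p}\le(C'd)^{2p}.\tag{1}$$

## 2. Rigidity

A *tuple* $\mathbf Z=(Z_t)$ is a finite family of real square matrices of the same size. Put
$$\langle\mathbf Z,\mathbf B\rangle=\sum_t\operatorname{tr}Z_t^\top B_t,\qquad \mathbf Z[X,Y]=(X^\top Z_tY)_t,\qquad \Omega_{ij}=\sum_t(Z_t)_{ij}^2 .$$
The *defect* of $\mathbf Z$ is
$$\operatorname{def}(\mathbf Z)=\sup_{\|U\|,\|V\|\le1}\Big|\langle\mathbf Z[U,V],\mathbf Z\rangle-\sum_{i,j}\Omega_{ij}U_{ii}V_{jj}\Big| .$$
Padding with zero rows and columns does not change the defect. Both terms are quadratic forms in $\mathbf Z$ of norm at most 1, so
$$|\operatorname{def}(\mathbf Z)-\operatorname{def}(\mathbf Z')|\le2\|\mathbf Z-\mathbf Z'\|\,(\|\mathbf Z\|+\|\mathbf Z'\|).\tag{2}$$

Let $\phi:[N]\to\mathbb R^k$ satisfy $\|\phi(i)\|\le1$. Define
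$$P_a=\operatorname{diag}(\phi(i)_a),\qquad W_{ij}=\langle\phi(i),\phi(j)\rangle,\qquad M^\phi=(P_aMP_b)_{a,b\in[k]} .$$
Call $\phi$ *$\delta$-spread* if $\sum_jW_{ij}^2\le\delta N$ for all $i$. Call it a *colouring* if its values lie in $\{0,e_1,\dots,e_k\}$, where $0$ means uncoloured. A colouring is $\delta$-spread when each colour class has at most $\delta N$ vertices.

**Proposition 4.** Fix $\delta\in(0,1)$. Let $\Gamma\sim\mathcal G(N,q)$ with $D=Nq\ge1/\delta$, and put $\mu=N^2q$. Let $\phi$ be deterministic and $\delta$-spread. With probability $1-o(1)$ as $N\to\infty$, uniformly in $q$ and $\phi$:

- (a) If $q\ge\delta^{1/4}$, the centred adjacency matrix $\bar\Gamma$ satisfies $\operatorname{def}(\bar\Gamma^\phi)\le C\delta^{1/8}\mu$.
- (b) If $q\le\delta$ and $\phi$ is a colouring, the adjacency matrix $M$ of every subgraph of $\Gamma$ satisfies $\operatorname{def}(M^\phi)\le C\delta^{1/8}\mu$.

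*Proof.* If $U$ is a contraction, so is $W\circ U=\sum_aP_aUP_a$, because $\sum_aP_a^2\preceq I$. For contractions $U,V$, set
$$b(M,M')=\sum_{i,j,i',j'}M_{ij}\,(W\circ U)_{ii'}\,(W\circ V)_{jj'}\,M'_{i'j'} .$$
Then $|b(M,M')|\le\|M\|_F\|M'\|_F$ and $\langle M^\phi[U,V],M^\phi\rangle=b(M,M)$.

Identify symmetric zero-diagonal matrices with vectors indexed by unordered pairs, and write $b(z,z')=\sum_{e,f}b_{ef}z_ez'_f$. The matrix $(b_{ef})$ has norm at most 2.

Suppose $|z_e|\le1$. The terms of $b(z,z)$ with $(i',j')=(i,j)$ are exactly those subtracted in the defect. The terms with $(i',j')=(j,i)$ total at most $\|U\|_F\|V\|_F\le N\le\delta\mu$ in absolute value. It therefore suffices to bound
$$\Theta=\sup\Big|\sum_{e\ne f}b_{ef}z_ez_f\Big| .$$
Let $x$ be the edge indicator vector of $\Gamma$. In (a), $z=x-q\mathbf 1$ and the supremum is over $U,V$. In (b), it is also over all $0/1$ vectors $z\le x$.

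**Step 1: two independent signed graphs.** Let $x'$ be an independent copy of $x$, and let $\omega,\omega'$ be independent vectors of uniform signs. Put $S=\omega\circ x$ and $S'=\omega'\circ x'$. We show
$$\mathbb E\sup_{U,V}|b(S,S')|\le C\delta^{1/8}\mu.\tag{3}$$

Obtain $S_0$ from $S$ by deleting all edges at vertices of degree above $2D$. Since $t\mathbf 1_{t>2D}\le2(t-D)_+^2/D$, and degrees have mean and variance at most $D$, we get $\mathbb E\|S-S_0\|_F^2\le4N\le4\delta\mu$.

Next we construct $S_0'$ from $S'$ so that
$$\mathbb E\|S'-S_0'\|_F^2\le3\sqrt\delta\,\mu,\qquad \max_{i,j}\|R_{ij}\|\le\tau:=C\delta^{1/8}\sqrt D,\tag{4}$$
where $R_{ij}=\operatorname{diag}(W_{i\cdot})\,S_0'\operatorname{diag}(W_{j\cdot})$.

In case (b), each nonzero $R_{ij}$ is the block between two colour classes. If these have sizes $n_1,n_2\le\delta N$, the corresponding block $M$ of $S'$ satisfies
$$\mathbb E\operatorname{tr}(MM^\top)^2\le n_1n_2q(1+2\delta D)\le3\delta D\,n_1n_2q .$$
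In every block, set the singular values above $\delta^{1/4}\sqrt D$ to zero. The squared Frobenius norm removed is at most $\operatorname{tr}(MM^\top)^2/(\sqrt\delta D)$. Summing over blocks gives (4).

In case (a), let $J_{ij}$ be the set of $l$ with $\max(|W_{il}|,|W_{jl}|)>\delta^{1/4}$. It has at most $2\sqrt\delta N$ elements, and
$$\|\operatorname{diag}(W_{i\cdot})\,S'\operatorname{diag}(W_{j\cdot})\|\le2\delta^{1/4}\|S'\|+\|S'_{J_{ij}\times J_{ij}}\| .$$
A symmetric $m\times m$ matrix with independent centred entries in $[-1,1]$ has norm at most $C(\sqrt m+t)$ with probability at least $1-4e^{-t^2}$ [V, Corollary 4.4.8]. So, outside an event of exponentially small probability, all the displayed norms are at most $C\delta^{1/4}\sqrt N\le\tau$. Put $S_0'=0$ on that event and $S_0'=S'$ otherwise. This gives (4).

Replacing $(S,S')$ by $(S_0,S_0')$ changes the left side of (3) by at most $C\delta^{1/4}\mu$. If $u_i,v_j$ are the rows of $U,V$, then
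$$|b(S_0,S_0')|=\Big|\sum_{i,j}(S_0)_{ij}\,u_i^\top R_{ij}v_j\Big|\le N\|\mathcal T\|,$$
where $\mathcal T$ is the block matrix with blocks $(S_0)_{ij}R_{ij}$.

Let $p=\lceil\ln N\rceil$. Expand $\operatorname{tr}(\mathcal T\mathcal T^\top)^p$ over closed walks and average over $\omega$. Only walks that use every edge an even number of times survive, and each contributes at most $N\tau^{2p}$. Thus
$$\mathbb E\|\mathcal T\|^{2p}\le N\tau^{2p}\sum_wq^{e(w)}.\tag{5}$$
Here $w$ runs over even closed walks of length $2p$ in $K_N$ whose underlying graph has maximum degree at most $2D$, and $e(w)$ counts distinct edges.

Call a step *closing* if its edge was previously used an odd number of times. Exactly $p$ steps are closing. The other $p$ steps have three types, whose choices have the following total weights:

- a new edge to a new vertex: at most $Nq=D$;
- a new edge to a visited vertex: at most $2pq=D\cdot2p/N$;
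- an old edge: at most $2D$.

Suppose $g$ steps have the second type, so that the underlying graph has cycle rank $g$. At any time, the edges used an odd number of times split into edge-disjoint cycles and at most one path, which ends at the current vertex. There are at most $g$ such cycles. So a closing step has at most $2g+1$ choices.

For large $N$ we have $2p/N\le e^{-p/2}$, and always $(2g+1)e^{-g/2}\le2$. Summing over the starting vertex and the at most $4^{2p}$ type sequences gives
$$\sum_wq^{e(w)}\le N\,4^{2p}(2D)^p\max_g\,(2g+1)^p(2p/N)^g\le N(64D)^p .$$
By (5), $\mathbb E\|\mathcal T\|\le C\tau\sqrt D$. This proves (3).

**Step 2: the mean of $\Theta$.** For a uniformly random set $J$ of pairs,
$$\sum_{e\neq f}b_{ef}z_ez_f=4\,\mathbb E_J\,b(z|_J,z|_{J^c}),$$
and $x|_J$, $x|_{J^c}$ are independent. In (a), Jensen's inequality and two symmetrizations give
$$\mathbb E\Theta\le4\,\mathbb E\sup|b(x-q\mathbf 1,x'-q\mathbf 1)|\le16\,\mathbb E\sup|b(S,S')| .$$

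In (b), we get $\mathbb E\Theta\le4\,\mathbb E\sup_{U,V,\,z\le x,\,z'\le x'}|b(z,z')|$. For any fixed family of vectors $y$ of norm at most $R$,
$$\mathbb E\sup_{y,\,z\le x}|\langle z,y\rangle|\le\mathbb E\sup_y\sum_ex_e|y_e|\le qNR+2\,\mathbb E\sup_y\sum_e\omega_ex_e|y_e|\le qNR+2\,\mathbb E\sup_y\Big|\sum_e\omega_ex_ey_e\Big| .$$
The last two steps are symmetrization and the contraction principle [BLM, Chapter 11]. The latter says that applying a 1-Lipschitz map fixing $0$ to each coordinate does not increase $\mathbb E\sup_y\sum_e\omega_ey_e$.

Apply this inequality first conditionally on $x'$, and then to $x'$ conditionally on $S$. Both times $\mathbb ER\le2\sqrt\mu$, and $qN\sqrt\mu=\sqrt q\,\mu\le\sqrt\delta\,\mu$. With (3), we obtain $\mathbb E\Theta\le C\delta^{1/8}\mu$ in both cases.

**Step 3: concentration.** The variable $\Theta$ is a maximum of values $|z^\top Mz|$, where $M$ is symmetric with zero diagonal and $\|M\|\le4$. If $(M,z)$ attains the maximum, resampling $x_e$ lowers $\Theta$ by at most $2|(Mz)_e|$. The Efron–Stein inequality [BLM, Theorem 3.1] gives $\operatorname{Var}\Theta\le64\,\mathbb E\|z\|^2\le64\mu$. Since $\mu\ge N\to\infty$, Chebyshev's inequality finishes the proof. ∎

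## 3. Decomposing an arbitrary tuple against a rigid one

We use the following theorem [NRV, Theorem 1].

> There are an absolute constant $c_0\in(0,1]$ and a polynomial-time algorithm that, given a real bilinear form $f$ on $n\times n$ matrices, returns orthogonal $X,Y$ with $f(X,Y)\ge c_0\max_{X',Y'\in O(n)}f(X',Y')$.

Contractions are convex combinations of orthogonal matrices. So this maximum is also the maximum of $|f|$ over contractions.

**Lemma 5.** For $K\ge1$ and $\theta\in(0,1)$ there are constants $\delta_0,r_0,\kappa,L_0>0$ with the following property. Given $\mu$ and tuples satisfying
$$\|\mathbf Z\|^2,\ \|\mathbf B\|^2\le K\mu,\qquad\operatorname{def}(\mathbf Z)\le\delta_0\mu,$$
one can compute in polynomial time:

(i) a number $h\in(0,1]$ and at most $r_0$ pairs $(X_s,Y_s)$ of orthogonal matrices such that, for all contractions $X,Y$,
$$\Big|\langle\mathbf Z[X,Y],\mathbf B\rangle-h\sum_s\sum_{i,j}\Omega_{ij}(XX_s^\top)_{ii}(YY_s^\top)_{jj}\Big|\le2\theta\mu;$$

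(ii) a set $\mathcal L\subset[n]^2$, with at most $L_0$ pairs in each row, such that for every permutation $\pi$ (with matrix $\Pi_{i,\pi(i)}=1$) and every $T\subset[n]$,
$$\langle\mathbf Z[I_T\Pi,\Pi],\mathbf B\rangle\ge3\theta\mu\quad\Longrightarrow\quad\sum_{i\in T:\,(i,\pi(i))\in\mathcal L}\ \sum_j\Omega_{ij}\ge\kappa\mu .$$

*Proof.* Put $h=c_0\theta/K$, $r_0=h^{-2}$ and $\delta_0=\theta/r_0$. Start with $\mathbf R=\mathbf B$, and apply [NRV] to the form $\langle\mathbf Z[X,Y],\mathbf R\rangle$. If the returned pair has value at least $c_0\theta\mu$, record it as $(X_s,Y_s)$, subtract $h\mathbf Z[X_s,Y_s]$ from $\mathbf R$, and repeat.

Each round lowers $\|\mathbf R\|^2$ by at least $2hc_0\theta\mu-h^2K\mu=h^2K\mu$. So there are at most $r_0$ rounds. At the end, $|\langle\mathbf Z[X,Y],\mathbf R\rangle|\le\theta\mu$ for all contractions. Also
$$\langle\mathbf Z[X,Y],\mathbf Z[X_s,Y_s]\rangle=\langle\mathbf Z[XX_s^\top,YY_s^\top],\mathbf Z\rangle .$$
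The defect bound now gives (i).

For (ii), put $\kappa=\theta/(2r_0)$ and $\mathcal L=\{(i,j):\max_s|(X_s)_{ij}|\ge\kappa/K\}$. Each row has at most $L_0=r_0K^2/\kappa^2$ pairs. Under the hypothesis of (ii), part (i) gives an $s$ with
$$\sum_{i\in T}|(X_s)_{i,\pi(i)}|\sum_j\Omega_{ij}\ge2\kappa\mu .$$
Entries smaller than $\kappa/K$ contribute at most $\kappa\mu$ to this sum. ∎

## 4. The algorithm for Theorem 2

It suffices to reach error $C\varepsilon nd$, with $C$ absolute, with probability $n^{-O(1)}$. We then rescale $\varepsilon$, repeat polynomially often, and keep the best permutation. In particular, we may *guess* among polynomially many possibilities. Runs that exceed their time bound are aborted.

**Bounding degrees.** Delete all edges at $F$-vertices of degree above $4d$. By (G1), at least half the edges at such a vertex lie outside $G$, so at most $4\xi nd$ edges are lost. Then delete all edges at $H$-vertices of degree above $2d/\varepsilon^2$. There are at most $\varepsilon n$ of these. Every overlap changes by at most $4(\xi+\varepsilon)nd$. After replacing $\xi$ by $5\xi$, we may assume both degree bounds.

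**Notation.** Call $q<\eta$ the *sparse case* and $q\ge\eta$ the *dense case*. Let $B$ be the adjacency matrix of $H$. Let $Z$ be the adjacency matrix of $F$, with $q$ subtracted from each off-diagonal entry in the dense case only. For a partial permutation matrix $X$, put
$$\operatorname{val}(X)=\langle X^\top ZX,B\rangle .$$
On full permutations this equals $2\,\mathrm{ov}_\pi(F,H)$ plus a constant.

For the analysis only, relabel $H$ so that the identity is optimal. Let $\Psi=Z\circ B$. Its rows have $\ell_1$ norm at most $5d$. Call $T\subset[n]$ *heavy* if
$$\operatorname{val}(I)-\operatorname{val}(I_{T^c})=\mathbf 1_T^\top\Psi(\mathbf 1+\mathbf 1_{T^c})\ge\varepsilon nd.\tag{6}$$
A *list* is a subset of $V(F)\times V(H)$. It *captures* $i$ if it contains $(i,i)$.

The next two propositions hold whp over $G$, simultaneously for all $F,H$. In the sparse case they require $\eta$ and $\xi$ to be small. In the dense case they hold for any fixed $\eta$ once $\xi$ is small. So we fix $\eta$ from the sparse case and choose $\xi$ last.

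**Proposition 6 (capture).** There are constants $c,L>0$ and a polynomial-time procedure that outputs a list of at most $Ln$ pairs. For every heavy $T$, with probability $n^{-O(1)}$ the list captures at least $cn$ vertices of $T$.

**Proposition 7 (assembly).** Fix $L'$. Suppose a list has at most $L'n$ pairs and its set of uncaptured vertices is not heavy. From it one can find, in polynomial time and with probability $n^{-O(1)}$, a permutation of value at least $\operatorname{val}(I)-22\varepsilon nd$.

*Proof of Theorem 2.* Run the capture procedure $\lfloor1/c\rfloor+1$ times independently, accumulating the lists. With probability $n^{-O(1)}$, every run that starts with a heavy uncaptured set captures $cn$ new vertices. On this event, at some stage the uncaptured set is not heavy. Guess that stage and apply Proposition 7. ∎

## 5. Capture in the dense case

Put $\mu=nd\ge\eta n^2$. Let $T$ be heavy and let $M=I_T\Psi/n$. By (6), the top singular value $\lambda$ of $M$ is at least $\lambda_0=\varepsilon\eta/2$. Choose $u,v$ with
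$$\|u\|^2=\|v\|^2=n,\qquad Mv=\lambda u,\qquad M^\top u=\lambda v .$$
Then $u$ is supported on $T$. Since $|M_{ij}|\le1/n$, we have $|\lambda u_i|,|\lambda v_i|\le1$.

Let $k$ be a large constant. Take independent triples $(s_a,\omega_a,\omega_a')$ for $a\in[k]$. Here $s_a$ is a uniform vertex, and $\omega_a,\omega_a'$ are signs with conditional means $\lambda v_{s_a}$ and $\lambda u_{s_a}$. The algorithm samples the seeds $s_a$, and guesses the signs and the seeds' partners in $H$. It forms
$$P_a=k^{-1/2}\operatorname{diag}(Z_{\cdot s_a}),\quad Q_a=k^{-1/2}\operatorname{diag}(B_{\cdot s_a}),\quad \mathbf Z=(P_aZP_b)_{a,b},\quad \mathbf B=(\omega_a\omega_b'Q_aBQ_b)_{a,b}.$$
We have $\Omega_{ij}\le1$ and $\|\mathbf Z\|^2,\|\mathbf B\|^2\le n^2\le\mu/\eta$.

**Signal.** We compute
$$\langle\mathbf Z[I_T,I],\mathbf B\rangle=\frac1{k^2}\sum_{a,b}\ \sum_{i\in T,\,j}(\omega_a\Psi_{is_a})\,\Psi_{ij}\,(\omega_b'\Psi_{js_b}).$$
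Each inner sum has absolute value at most $n^2$. For $a\ne b$, its mean is $(\lambda^2u)^\top\Psi(\lambda^2v)=\lambda^5n^2$. So for $k\ge4\lambda_0^{-5}$, the whole expression has mean at least $\lambda_0^5n^2/2$. It is therefore at least $\lambda_0^5n^2/4$ with probability at least $\lambda_0^5/4$.

We use Lemma 5 with $K=1/\eta$ and $\theta=\lambda_0^5/12$. Its constants do not depend on $k$.

**Defect.** Fix distinct seeds and reveal the edges of $G$ at them. Let $\phi(i)=k^{-1/2}(\bar A_{is_a})_a$ for non-seeds, and $\phi(i)=0$ for seeds. Under (G2),
$$\sum_jW_{ij}^2\le\|\bar A\|^2/k\le\delta n\qquad\text{if }k\ge C/\delta .$$
Given $\phi$, the tuple $\bar A^\phi$ involves only unrevealed edges, so Proposition 4(a) applies when $\delta\le\eta^4$. By Markov's inequality, whp $G$ satisfies $\operatorname{def}(\bar A^\phi)\le C\delta^{1/8}\mu$ for all but an $o(1)$ fraction of seed tuples. This event does not involve $F$, $H$ or $T$.

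Entry $(a,b,i,j)$ of $\mathbf Z-\bar A^\phi$ has absolute value at most $2/k$. It vanishes unless $i$ or $j$ is a seed, or one of $ij,\ is_a,\ js_b$ lies in $F\triangle G$. Averaging over the seeds,
$$\mathbb E\|\mathbf Z-\bar A^\phi\|^2\le24\xi\mu+8kn .$$

Choose $\delta$ small, then $k$ large, then $\xi$ small. By Markov's inequality and (2), with probability at least $\lambda_0^5/8$ we have both $\operatorname{def}(\mathbf Z)\le\delta_0\mu$ and signal at least $3\theta\mu$. Since $\sum_j\Omega_{ij}\le n$, the list from Lemma 5(ii) then captures at least $\kappa\eta n$ vertices of $T$. ∎

## 6. Capture in the sparse case

We first capture vertices near the seeds, and then use them to capture a constant fraction of $T$.

The parameters are chosen sufficiently small in the order $\delta,\eta_0,\xi$, and we assume $q<\eta_0$. The constants $C,c,K,\theta,\kappa,L$ in this section, with or without subscripts, depend only on $\varepsilon,\gamma$.

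Let $\ell$ be the largest integer with $d^\ell\le\eta_0n$, so $1\le\ell\le1/\gamma$. Ignoring the rounding of $N$, set
$$m=d^\ell,\qquad k=\big\lceil\delta^{-1}\max(1,1/(mq))\big\rceil,\qquad N=2km,\qquad D=Nq,\qquad\mu=N^2q .$$
Since $mq>\eta_0$, the number $k$ is bounded independently of $n$. For large $n$,
$$D\ge\max(1/\delta,\ nq^2),\qquad km/n\le2\eta_0/\delta,\qquad d^{2\ell+1}\ge n.\tag{7}$$

For $u\ne v$, consider the $G$-walks of length at most $\ell$ that start in $\{u,v\}$. Call one *private* if no other has the same endpoint. Whp:

- **(G3)** For every $u\ne v$, at most $6\eta_0m$ of these walks are not private.

To prove this, explore $G$ from $\{u,v\}$ level by level. Given a level of size $s$, the next is binomial with $n-o(n)$ trials and success probability $1-(1-q)^s\in[sq(1-sq/2),\,sq]$. By Chernoff's bound, with probability $1-n^{-\omega(1)}$, level $t<\ell$ has $(2+o(1))d^t$ vertices and level $\ell$ has at least $(2-2\eta_0-o(1))m$. By (G1) there are at most $(2+o(1))m$ walks. So walks outnumber endpoints by at most $3\eta_0m$, and at most twice that many are not private.

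### The tuples

Sample independent uniform seeds $s_1,\dots,s_k$ and guess their partners in $H$. Let $E_a$ be the set of endpoints of length-$\ell$ walks from $s_a$ in $F$. Define $E_a'$ likewise in $H$. Put $E=\bigcup_aE_a$, so $|E|\le CN$. Let
$$Z_{ab}=I_{E_a}ZI_{E_b},\qquad B_{ab}=I_{E_a'}BI_{E_b'}\qquad(a\ne b),$$
and $Z_{aa}=B_{aa}=0$. A fixed vertex lies in $E_a$, or in $E_a'$, with probability at most $Cm/n$. Hence $\mathbb E\|\mathbf Z\|^2,\ \mathbb E\|\mathbf B\|^2\le C\mu$.

### Signal

Let $T$ be heavy and put $\alpha=\varepsilon/6$. By (6), at least $2\alpha nd$ edges of $F\cap G\cap H$ meet $T$. Repeatedly remove vertices of degree below $\alpha d$ from this graph. The remaining graph $\Lambda$ has minimum degree at least $\alpha d$, and at least $\alpha nd$ of its edges meet $T$. By (G1), the set
$$T_1=\{u:\ |N_\Lambda(u)\cap T|\ge\alpha d/2\}$$
has at least $\alpha n/4$ vertices.

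Let $Y$ count the quadruples $(a,b,u,v)$ with $a\ne b$, $u\in T_1$ and $uv\in\Lambda$ such that length-$\ell$ walks in $\Lambda$ join $u$ to $s_a$ and $v$ to $s_b$. Then
$$Y\le\langle\mathbf Z[I_{T_1\cap E},I],\mathbf B\rangle .$$
By (G3), length-$\ell$ walks in $\Lambda$ from any of its vertices reach at least $(\alpha^\ell-6\eta_0)m\ge\alpha^\ell m/2$ endpoints. Therefore
$$\mathbb EY\ge k(k-1)\cdot\frac{\alpha^2nd}4\cdot\Big(\frac{\alpha^\ell m}{2n}\Big)^2\ge c\mu .$$
Also $Y\le\sum_{a\neq b}(A^{2\ell+1})_{s_as_b}$. So (1) and (7) give
$$(\mathbb EY^2)^{1/2}\le k^2\|A^{2\ell+1}\|_F/n\le C\mu .$$
By the Paley–Zygmund and Markov inequalities, there are constants $c_1,\theta,K$ such that, with probability at least $c_1$,
$$Y\ge3\theta\mu,\qquad\|\mathbf Z\|^2,\ \|\mathbf B\|^2\le K\mu.\tag{8}$$
Take $\delta_0,\kappa,L_0$ from Lemma 5 for these $K,\theta$.

### Defect

Let $V_a$ be the set of vertices at $G$-distance exactly $\ell$ from $s_a$ and more than $\ell$ from all other seeds. Let $\Gamma$ be the subgraph of $G$ induced on $\bigcup_aV_a$. Let $\phi$ be the colouring with classes $V_a$.

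For fixed seeds, the sets $V_a$ are determined by the pairs that meet a vertex within distance $\ell-1$ of a seed. No pair inside $\bigcup_aV_a$ is among these. Under (G1), $|V_a|\le2m\le\delta N$. Condition on the revealed pairs and pad with uncoloured dummy vertices. Then $\Gamma$ is an induced subgraph of a $\mathcal G(N,q)$ graph, and with probability $1-o(1)$,
$$\operatorname{def}(M^\phi)\le C\delta^{1/8}\mu\ \text{ for all }M\subset\Gamma,\qquad\sum_{u\in R}\deg_\Gamma(u)\le|R|D+C\sqrt\delta\,\mu\ \text{ for all }R.\tag{9}$$
The first bound is Proposition 4(b). The second follows from Bernstein's inequality and a union bound over $2^N$ sets, since $N\le\delta\mu$. By Markov's inequality, whp $G$ satisfies (9) for all but an $o(1)$ fraction of seed tuples.

Call a nonzero entry $(a,b,u,v)$ of $\mathbf Z$ *regular* if $uv\in G$, $u\in V_a$ and $v\in V_b$. The regular entries form the tuple $M^\phi$ for some subgraph $M\subset\Gamma$.

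Every nonzero entry arises from an $F$-walk of length $2\ell+1$ from $s_a$ to $s_b$ with middle edge $uv$. There are at most $Cndm^2$ walks of this length. Each has endpoints $(s_a,s_b)$ with probability $n^{-2}$. The entry is regular unless one of the following occurs.

1. The walk uses an edge outside $G$. At most $C\xi ndm^2$ walks do so.
2. The walk lies in $G$, but one of its halves is not private for $\{u,v\}$. By (G3), this applies to at most $C\eta_0ndm^2$ walks.
3. A third seed lies within $G$-distance $\ell$ of $\{u,v\}$. This has conditional probability at most $3km/n$.

So the expected number of irregular entries is at most $C(\xi+\eta_0/\delta)\mu$. Similarly, the expected number of pairs $(u,i)$ with $u\in E$ and $ui\in F\setminus G$ is at most $C\xi kmd\le C\xi Dn$.

By Markov's inequality, with probability at least $c_1/2$ the seeds satisfy (8), (9) and
$$\#\{\text{irregular entries}\}\le\delta\mu,\qquad\#\{(u,i):u\in E,\ ui\in F\setminus G\}\le\delta Dn.\tag{10}$$
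Fix such seeds. By (2), $\operatorname{def}(\mathbf Z)\le\delta_0\mu$.

Apply Lemma 5(ii), and keep only the pairs whose first coordinate lies in $E$. This gives a list $\mathcal L_0$ of at most $CN$ pairs. Let $R\subset T_1\cap E$ be the set of vertices of $T_1$ that it captures. By Lemma 5(ii), (9) and (10),
$$\kappa\mu\le|R|D+C\sqrt\delta\,\mu,\qquad\text{so}\qquad|R|\ge\kappa N/2 .$$

### Propagation

For each vertex $j$ of $H$, let
$$S_j=\{u:\ (u,u')\in\mathcal L_0\text{ for some }u'\in N_H(j)\}.$$
Then $\sum_j|S_j|\le CNd=CDn$, and $N_\Lambda(j)\cap R\subset S_j\cap N_F(j)$.

Put $\kappa_1=\kappa\alpha/16$. The definition of $T_1$, together with (G2) and $|R|\le CN$, gives
$$\sum_{j\in T}|N_\Lambda(j)\cap R|\ge4\kappa_1Dn,\qquad\sum_j|N_\Lambda(j)\cap R|^2\le\|A\mathbf 1_R\|^2\le CD^2n .$$
By Cauchy–Schwarz, there is a constant $c_2>0$ such that at least $4c_2n$ vertices $j\in T$ satisfy $|S_j\cap N_F(j)|\ge2\kappa_1D$. Choose a constant $K_1\ge2$ so that at most $c_2n$ vertices have $|S_j|>K_1D$. Let $L_1=\lceil24K_1/\kappa_1\rceil$. Whp:

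- **(G4)** For every set $S$ with $|S|\le K_1D$, fewer than $L_1$ vertices have at least $\kappa_1D$ $G$-neighbours in $S$.

Indeed, we may take $|S|=\lfloor K_1D\rfloor$. A violation gives $L_1$ vertices joined to $S$ by at least $\kappa_1DL_1/2$ distinct edges. Since $en/D\le q^{-3}$ by (7), the probability of a violation is at most
$$n^{L_1}\cdot q^{-3K_1D}\cdot2^{L_1K_1D}\cdot q^{\kappa_1DL_1/2}.$$
Each of the first three factors is at most $q^{-\kappa_1DL_1/8}$. For the first, use $D\ge1/\delta\ge24/\kappa_1$ if $q\le n^{-1/3}$, and $D\ge nq^2\ge n^{1/3}$ otherwise. For the second, use the choice of $L_1$. For the third, take $\eta_0$ small. So the probability is at most $q^{\kappa_1DL_1/8}\le n^{-L_1}$.

The procedure now forms all pairs $(i,j)$ with
$$|S_j|\le K_1D\qquad\text{and}\qquad|S_j\cap N_F(i)|\ge2\kappa_1D .$$
These capture at least $3c_2n$ vertices of $T$. It then deletes every row $i$ that contains more than $L_1/c_2$ pairs, and outputs the rest.

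Call $i$ *spoiled* if more than $\kappa_1D$ edges of $F\setminus G$ join it to $E$. By (10), at most $\delta n/\kappa_1\le c_2n$ vertices are spoiled. By (G4), each $j$ is paired with fewer than $L_1$ unspoiled vertices, so at most $c_2n$ unspoiled rows are deleted. The output therefore has at most $L_1n/c_2$ pairs and captures at least $c_2n$ vertices of $T$. This completes the proof of Proposition 6. ∎

## 7. Assembly

We prove Proposition 7. Discard the pairs whose $H$-vertex occurs in more than $L'/\varepsilon$ pairs. This affects at most $\varepsilon n$ vertices of $H$. The set $R$ of vertices still captured therefore satisfies
$$\operatorname{val}(I_R)\ge\operatorname{val}(I)-11\varepsilon nd .$$

**Applying the decomposition.** Fix in advance a colouring $\phi$ of all of $[n]$, with $O(1/\delta)$ classes of size at most $\delta n$. Allow colour $a$ at an $H$-vertex $j$ if the list pairs $j$ with a vertex of colour $a$. Let $Q_a$ project onto these vertices $j$. Put
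$$\mathbf Z=Z^\phi,\qquad\mathbf B=(Q_aBQ_b)_{a,b},\qquad\mu=nd .$$
Each $j$ allows at most $L'/\varepsilon$ colours. So $\|\mathbf Z\|^2,\|\mathbf B\|^2\le K\mu$, with $K$ independent of $\delta$.

The matrix $Z$ is within Frobenius distance $\sqrt{2\xi\mu}$ of $\bar A$ in the dense case, and of the adjacency matrix of $F\cap G$ in the sparse case. By Proposition 4 and (2), Lemma 5 applies with $\theta=\varepsilon$ once $\delta$ and $\xi$ are small. In the sparse case this requires $\eta\le\delta$; we take $\eta=\min(\eta_0,\delta)$.

Call a partial permutation $X$ *allowed* if it sends each vertex in its domain to a vertex allowing its colour. Then $I_R$ is allowed. Every allowed $X$ satisfies
$$\operatorname{val}(X)=\langle\mathbf Z[X,X],\mathbf B\rangle=h\sum_su_s(X)^\top\Omega\,v_s(X)\pm2\varepsilon nd .$$
Here $\Omega=Z\circ Z$, and $u_s(X),v_s(X)\in[-1,1]^n$ are the diagonals of $XX_s^\top$ and $XY_s^\top$. They are linear in $X$.

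**Reducing to boundedly many statistics.** Let $p=\lceil1/\gamma\rceil$. There is a symmetric matrix $M$ with
$$\sum_{i,j}|\Omega_{ij}-M_{ij}|\le2\xi nd,\qquad(\operatorname{tr}M^{2p})^{1/(2p)}\le Cd .$$
In the dense case take $M=\Omega$, whose Frobenius norm is at most $n\le d/\eta$. In the sparse case take the adjacency matrix of $F\cap G$ and use (1). Both constraints are convex, so we can compute such an $M$ with the bounds doubled.

Only $O(1)$ eigenvalues $\lambda_t$ of $M$ exceed $\varepsilon d/r_0$ in absolute value, and each is $O(d)$. Let $w_t$ be the corresponding orthonormal eigenvectors. For small $\xi$, every allowed $X$ satisfies
$$\operatorname{val}(X)=h\sum_{s,t}\lambda_t\,\langle w_t,u_s(X)\rangle\langle w_t,v_s(X)\rangle\pm4\varepsilon nd.\tag{11}$$
Call these $O(1)$ inner products the *statistics* of $X$. They lie in $[-\sqrt n,\sqrt n]$. Changing each by $o(\sqrt n)$ changes the sum in (11) by $o(nd)$.

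**Rounding.** Guess the statistics of $I_R$ to within 1. By linear programming, find a fractional allowed matching whose statistics are within 1 of the guess. By the Birkhoff and Carathéodory theorems, we can compute a convex combination of $O(1)$ allowed matchings with the same statistics.

We merge these two at a time. To replace $tX+(1-t)X'$ by one matching, note that $X\cup X'$ consists of paths and cycles. Delete $O(\sqrt n)$ edges so that each component has at most $\sqrt n$ edges. Independently in each component, keep the $X$-edges with probability $t$, and the $X'$-edges otherwise.

In a statistic defined by an eigenvector $w$, an edge in row $i$ has coefficient at most $|w(i)|$ in absolute value. So the squared coefficients over $X\cup X'$ sum to at most 2. By Cauchy–Schwarz, the deletion changes the statistic by $O(n^{1/4})$, and the random choice has variance $O(\sqrt n)$. After all merges, whp every statistic has moved by $o(\sqrt n)$. By (11), the resulting allowed matching $X$ has
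$$\operatorname{val}(X)\ge\operatorname{val}(I_R)-9\varepsilon nd .$$

**Completion.** Extend $X$ uniformly at random to a permutation $\Pi$. In the sparse case all entries are nonnegative, so the value cannot decrease.

In the dense case, let $T$ be the set of unmatched rows of $X$. Off the diagonal, $\mathbb E[\Pi B\Pi^\top]-XBX^\top$ equals $\mathbf 1_Ty^\top+y\mathbf 1_T^\top$ for some $y\in[0,1]^n$. Hence
$$|\mathbb E\operatorname{val}(\Pi)-\operatorname{val}(X)|\le2n\|\bar A\|+2\xi nd\le\varepsilon nd .$$
Since $|\operatorname{val}|\le5nd$, with probability bounded away from zero we have $\operatorname{val}(\Pi)\ge\operatorname{val}(X)-2\varepsilon nd$. This proves Proposition 7, and with it Theorem 2. ∎

## 8. Proofs of Theorems 3 and 1

In both models, relabel so that $\pi^*$ is the identity. The summands of
$$\mathrm{ov}_\pi(G,H_0)=\sum_e\mathbf 1_{e\in G}\,\mathbf 1_{\pi(e)\in H_0}$$
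split into three families of independent variables: properly 3-colour the cycles of $\pi$ acting on pairs. Bernstein's inequality and a union bound over $n!$ permutations show that whp
$$\max_\pi|\mathrm{ov}_\pi-\mathbb E\,\mathrm{ov}_\pi|\le n\sqrt d\,\log n=o(nd).\tag{12}$$

If $\pi$ moves $t$ vertices, it moves all but at most $n/2$ of the pairs that meet them. A moved pair contributes at most $q^2$ to $\mathbb E\,\mathrm{ov}_\pi$. So in both models, whp, for all $\pi$,
$$\mathrm{ov}_{\mathrm{id}}(G,H_0)-\mathrm{ov}_\pi(G,H_0)\ge\beta dt/4-o(nd).\tag{13}$$

We also need a clean-up step of a standard kind.

**Lemma 8.** Fix $\alpha\in(0,1)$. Let $F,H,H_1$ be graphs on $[n]$, where the adjacency matrix of $H_1$ is within $O(\sqrt d)$ of $q\mathbf 1\mathbf 1^\top$ in operator norm. Suppose all but $b\le\alpha n/32$ vertices $j$ satisfy
$$|N_F(j)\cap N_H(j)|\ge\max_{i\ne j}|N_F(i)\cap N_H(j)|+\alpha d,\qquad|N_H(j)\setminus N_{H_1}(j)|\le\alpha d/8 .$$
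Given $F$, $H$ and any permutation $\tau$ that differs from the hidden identity at no more than $\alpha n/8$ vertices, one can compute in polynomial time a permutation that differs from it at no more than $4b$ vertices.

*Proof.* For each $j$, let $g(j)$ be a vertex $i$ maximizing $|\tau(N_F(i))\cap N_H(j)|$. Let $S$ be the set moved by $\tau$. Each score differs from $|N_F(i)\cap N_H(j)|$ by at most $|N_H(j)\cap S|$. So $g(j)=j$ unless $j$ is exceptional or $|N_{H_1}(j)\cap S|>\alpha d/4$. Since $q|S|\le\alpha d/8$, the spectral assumption limits the latter vertices to $O(|S|/d)\le|S|/4$.

Form a new permutation by sending each $i$ in the image of $g$ to one of its preimages, and extending arbitrarily. It has at most $2b+|S|/2\le\alpha n/8$ errors. After $\lceil\log_2n\rceil+1$ rounds, there are fewer than $4b+1$. ∎

### Proof of Theorem 3

In (Inh), couple $G$ as a subgraph of a $\mathcal G(n,q)$ graph; for large $n$ we have $q<\eta$. Thus in both models Theorem 2 applies to the edited graphs $F,H$, with any fixed accuracy $\varepsilon'$, provided $\xi$ is small.

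The edits change each overlap by at most $2\xi nd$. By (13), the output misplaces at most $4(\varepsilon'+4\xi+o(1))n/\beta$ vertices. This is below $\min(\varepsilon,\beta/32)\,n$ for small $\varepsilon'$ and $\xi$.

For exact recovery, Chernoff's bound gives whp, for all $i\ne j$,
$$|N_G(j)\cap N_{H_0}(j)|-|N_G(i)\cap N_{H_0}(j)|\ge\beta d/3 .$$
With at most $\xi d$ edits per vertex, this margin stays above $\beta d/4$. Couple $H_0$ as a subgraph of $H_1\sim\mathcal G(n,q)$, and apply Lemma 8 with $\alpha=\beta/4$ and $b=0$.

For detection, (12) shows that for two independent graphs all overlaps equal $q^2\binom n2+o(nd)$. Under (ER), the identity exceeds this by at least $\beta nd/4-o(nd)$. So it suffices to threshold the computed overlap at $q^2\binom n2+\beta nd/8$. ∎

### Proof of Theorem 1

Let $\zeta>0$ be small in terms of $\varepsilon$. Relabel $H$ so that the identity is optimal, with distance $\Delta$.

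If $|H|>nd/\zeta$, all distances lie in $|H|\pm nd$, and any permutation will do. Otherwise, Theorem 2 gives a permutation $\tau$ with $\mathrm{dist}_\tau(G,H)\le\Delta+\varepsilon\zeta nd$. This suffices if $\Delta\ge\zeta nd$. The algorithm also runs the following refinement, which handles $\Delta<\zeta nd$, and returns the better result.

Suppose $\Delta<\zeta nd$. Then $\mathrm{dist}_\tau(G,G)\le3\zeta nd$. By (13) with $H_0=G$ and $\beta=1$, the permutation $\tau$ moves at most $7\zeta n$ vertices.

At most $200\Delta/d$ vertices meet more than $d/100$ pairs of $G\triangle H$. By (G1), all other vertices satisfy the conditions of Lemma 8 with $F=H_1=G$ and $\alpha=0.4$. After applying that lemma, we may assume that $\tau$ moves at most $800\Delta/d$ vertices.

Identify permutations with their matrices, and consider the symmetric bilinear form $f(X,Y)=\langle X^\top AY,B\rangle$. By linear assignment, compute a permutation $\sigma$ maximizing $f(\sigma,\tau)$. In the inequality $f(\sigma,\tau)\ge f(I,\tau)$, replacing $B$ by $A$ and $\tau$ by $I$ changes each side by at most $C\Delta$. Hence
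$$\sum_i|N_G(i)\cap N_G(\sigma(i))|\ge\sum_i\deg_G(i)-C\Delta .$$
By (G1), each vertex moved by $\sigma$ loses at least $0.4d$ in this sum. So the set $R$ of vertices moved by $\sigma$ or $\tau$ has size at most $C\Delta/d$.

Now
$$f(\sigma,\sigma)-f(I,I)=2\big[f(\sigma,\tau)-f(I,\tau)\big]+f(\sigma-\tau,\sigma-\tau)-f(I-\tau,I-\tau).$$
The bracket is nonnegative. By (G2), each of the last two terms has absolute value at most
$$2\,\mathbf 1_R^\top A\mathbf 1_R\le2q|R|^2+C\sqrt d\,|R|\le C(\zeta+d^{-1/2})\Delta ,$$
with $C$ absolute. Since $\mathrm{dist}_\sigma(G,H)=|G|+|H|-f(\sigma,\sigma)$, we conclude that
$$\mathrm{dist}_\sigma(G,H)\le(1+C\zeta+o(1))\Delta\le(1+\varepsilon)\Delta .\qquad∎$$

## References

- [AFK] S. Arora, A. Frieze, H. Kaplan. A new rounding procedure for the assignment problem with applications to dense graph arrangement problems. *Math. Program.* 92 (2002).
- [AH] T. Ameen, B. Hajek. Robust graph matching when nodes are corrupt. arXiv:2310.18543.
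- [BCLSS] B. Barak, C.-N. Chou, Z. Lei, T. Schramm, Y. Sheng. (Nearly) efficient algorithms for the graph matching problem on correlated random graphs. NeurIPS 2019.
- [BES] L. Babai, P. Erdős, S. Selkow. Random graph isomorphism. *SIAM J. Comput.* 9 (1980).
- [BLM] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford, 2013.
- [CR] S. Chai, M. Rácz. Efficient graph matching for correlated stochastic block models. arXiv:2412.02661.
- [DDL] J. Ding, H. Du, Z. Li. Low-degree hardness of detection for correlated Erdős–Rényi graphs. arXiv:2311.15931.
- [DFW] J. Ding, Y. Fei, Y. Wang. Efficiently matching random inhomogeneous graphs via degree profiles. arXiv:2310.10441.
- [DGNN] A. Dahan, M. Grohe, D. Neuen, T. Novotný. Robust graph isomorphism, quadratic assignment and VC dimension. arXiv:2604.12584.
- [DL] J. Ding, Z. Li. A polynomial-time iterative algorithm for random graph matching with non-vanishing correlation. arXiv:2306.00266.
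- [FK] A. Frieze, R. Kannan. Quick approximation to matrices and applications. *Combinatorica* 19 (1999).
- [HJLL] D. Huang, A. Jiao, S. Li, Z. Li. Graph matching in random geometric graphs I: efficient algorithms. arXiv:2610.16675.
- [HT] U. Haagerup, S. Thorbjørnsen. Random matrices and K-theory for exact C\*-algebras. *Doc. Math.* 4 (1999).
- [JST] F. G. Jeronimo, S. Srivastava, M. Tulsiani. Near-linear time decoding of Ta-Shma's codes via splittable regularity. STOC 2021.
- [Li] Z. Li. Robust random graph matching in dense graphs via an approximate message passing type algorithm. arXiv:2412.16457.
- [LR] J. Lei, A. Rinaldo. Consistency of spectral clustering in stochastic block models. *Ann. Statist.* 43 (2015).
- [MWXY1] C. Mao, Y. Wu, J. Xu, S. H. Yu. Testing network correlation efficiently via counting trees. *Ann. Statist.* 52 (2024).
- [MWXY2] C. Mao, Y. Wu, J. Xu, S. H. Yu. Random graph matching at Otter's threshold via counting chandeliers. STOC 2023.
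- [MX] E. Mossel, J. Xu. Seeded graph matching via large neighborhood statistics. *Random Structures Algorithms* 57 (2020).
- [NRV] A. Naor, O. Regev, T. Vidick. Efficient rounding for the noncommutative Grothendieck inequality. *Theory Comput.* 10 (2014).
- [OWWZ] R. O'Donnell, J. Wright, C. Wu, Y. Zhou. Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random graphs. arXiv:1401.2436.
- [P] G. Pisier. Quantum expanders and geometry of operator spaces. *J. Eur. Math. Soc.* 16 (2014).
- [V] R. Vershynin. *High-Dimensional Probability*. Cambridge, 2018.
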